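\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ve{\varepsilon}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\x{\mathbf{x}}
\newcommand\y{\mathbf{y}}
\newcommand\e{\mathbf{e}}
\newcommand\bal{\boldsymbol{\alpha}}
\DeclareMathOperator\rad{rad}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Sums of three powerful numbers]{Sums of three powerful numbers\\ beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

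\begin{document}

\begin{abstract}
For $p\geq q\geq r\geq 2$, let $N(B)$ count the coprime solutions of
$a+b=c\leq B$ with $a$ being $p$-full, $b$ being $q$-full and $c$ being
$r$-full. We prove that $N(B)\ll_r B^{12/(13r)}$ for all large $r$. For
$p=q=r$, the exponent obtained by Browning and Verzobio is
$2/r-(1+o(1))/r^2$. It follows that, for large $r$, almost no $r$-full number
is a sum of two coprime $r$-full numbers. We also save a power of $B$ over the
square root of the trivial bound whenever $q/r$ is bounded and $r$ is large.
The proofs rest on an estimate for monomial congruences modulo an $r$-th power,
in terms of the mean difference of the exponents.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Campana's theory of orbifolds~\cite{campana} singles out the rational points
of a variety which meet a given boundary, modulo each prime, either with high
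multiplicity or not at all. Counting these points is already difficult on a
line with three marked points. Given integers $p\geq q\geq r\geq2$, we study
the orbifold
\[
\left(\PP^1,\ \left(1-\tfrac1p\right)[0]+\left(1-\tfrac1q\right)[1]
+\left(1-\tfrac1r\right)[\infty]\right).
\]
A positive integer is $r$-full if each of its prime factors divides it at
least $r$ times. Writing $\mathcal S_r$ for the set of such integers, the
Campana points $(a:c)$ with $0<a<c\leq B$ are counted by
\[
N(B)=\#\left\{(a,b,c)\in\mathcal S_p\times\mathcal S_q\times\mathcal S_r:
a+b=c\leq B,\ \gcd(a,b,c)=1\right\}.
\]

If $1/p+1/q+1/r>1$, the growth of $N(B)$ is the subject of a conjecture of
Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado~\cite{pstva}. Upper bounds
for $p=q=r=2$ have been given by Browning and Van Valckenborgh~\cite{bvv} and
by Heath-Brown~\cite{hb-sqfull}. If $1/p+1/q+1/r<1$, which is the case that
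concerns us, the $abc$ conjecture implies that $N(B)$ is bounded. There are
$\asymp_r B^{1/r}$ elements of $\mathcal S_r$ up to $B$, and so counting the
choices of $a$ and $b$ gives the trivial bound
\begin{equation}\label{eq:triv}
N(B)\ll_{p,q}B^{1/p+1/q}.
\end{equation}
Browning and Verzobio~\cite[Theorem 1.1]{bv} have shown that if $p=r+u$ and
$q=r+v$, with $u\geq v\geq0$ fixed and $r$ large, then this exponent can be
lowered by $r^{-2}+O_{u,v}(r^{-5/2})$. The triples counted by $N(B)$ satisfy
$\rad(abc)<c^{\lambda}$ with $\lambda=3/r$. Such triples have been studied by
Bernert, Browning, Lichtman and Ter\"av\"ainen~\cite{bblt}, whose estimates
are nontrivial for $\lambda>9/11$.

Our main result removes more than half of the trivial exponent $2/r$. Put
\[
\theta_0=\frac{9}{7+4\log 2}=0.9209\ldots
\]

\begin{theorem}\label{t:main}
Let $\theta>\theta_0$. If $r$ is sufficiently large in terms of $\theta$, then
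\[
N(B)\ll_{\theta,r}B^{\theta/r}
\]
for all $p\geq q\geq r$.
\end{theorem}

One may take $\theta=12/13$. For $p=r+u$ and $q=r+v$, the saving over
\eqref{eq:triv} is then
\[
\frac{14}{13r}+O_{u,v}(r^{-2}).
\]
The significance of having $\theta<1$ is twofold. First, $B^{1/r}$ is the
bound that square-root cancellation in the relevant character sums produces.
Second, it is the order of the number of available values of $c$. Thus, for
large $r$, all but a proportion $O_r(B^{-1/(13r)})$ of the $r$-full numbers up
to $B$ fail to be a sum of two coprime $r$-full numbers.

We can pass the square root of \eqref{eq:triv} in a much wider range, with no
upper bound on $p$.

\begin{theorem}\label{t:wide}
For each $C\geq1$ there exists $\vartheta<\frac12$ such that
\[
N(B)\ll_{C,r}B^{\vartheta(1/p+1/q)}
\]
whenever $p\geq q\geq r$, $q\leq Cr$, and $r$ is sufficiently large in terms
of $C$.
\end{theorem}

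Short of finiteness, the natural goal is a bound $N(B)\ll B^{o(1/r)}$ as
$r\to\infty$. We have not been able to prove this. We do obtain it when the
radical of $ab$ is close to its largest possible size $B^{1/p+1/q}$, as it is
for almost all pairs $(a,b)\in\mathcal S_p\times\mathcal S_q$ up to $B$.

\begin{theorem}\label{t:typical}
For each $\ve>0$ there exists $\gamma>0$ with the following property. If
$p\geq q\geq r$ and $r$ is sufficiently large in terms of $\ve$, then the
triples with $\rad(ab)\geq B^{1/p+1/q-\gamma/r}$ contribute
$O_{\ve,r}(B^{\ve/r})$ to $N(B)$.
\end{theorem}

\medskip

These results depend on an estimate for monomial congruences in many
variables. Let $0<\delta<1$. Call a pair
$(\e,\bal)\in\ZZ^k\times\RR_{\geq0}^k$ \emph{admissible} if $e_1,\dots,e_k$
are distinct and
\[
r\leq|e_i|\leq r/\delta\quad(1\leq i\leq k),
\qquad \sum_{i=1}^k|e_i|\alpha_i\leq3r.
\]
Write $\x^{\e}=x_1^{e_1}\cdots x_k^{e_k}$. For $R\geq2$, $m\in\NN$ and an
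integer $\lambda$ coprime to $m$, let
\[
S(R,m,\lambda)=\left\{\x\in\NN^k:
\begin{array}{l}
x_i\leq R^{\alpha_i}\ (1\leq i\leq k),\quad
\x^{\e}\equiv\lambda\bmod m^r,\\
x_1\cdots x_k\text{ is squarefree and coprime to }m
\end{array}\right\}.
\]
We measure the spread of the exponents by the weighted mean difference
\begin{equation}\label{eq:G}
G=\frac1r\sum_{i<j}\alpha_i\alpha_j\bigl||e_i|-|e_j|\bigr|.
\end{equation}

\begin{theorem}\label{t:cong}
Let $r$ be sufficiently large in terms of $\delta$, let $(\e,\bal)$ be
admissible, and let $\mu>\sqrt{9G/8}$. If $m\geq R^\mu$ and $m$ has a divisor
in $[R^\delta,R^{3\delta}]$, then
\[
\#S(R,m,\lambda)\ll_{\delta,r,\e,\bal,\mu}mR^{13\delta}.
\]
\end{theorem}

The number of variables does not enter the exponent here, which matters
because it has order $r$ in our application. The proof is an $m$-adic form of
the approximate determinant method of Heath-Brown~\cite{hb-n2}, which descends
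from work of Bombieri and Pila~\cite{bp}. The closest precedents are the
applications to pairs of power-free numbers by Reuss~\cite{reuss} and by
Dietmann and Marmon~\cite{dm}, which count rational points near a real
monomial curve. We choose the monomials in the determinant from a polygon
adapted to $(\e,\bal)$. We then treat the auxiliary curves by comparing their
Newton polygons with the prime factorization of $\x^{\e}$.

To deduce Theorem~\ref{t:main}, we write each of $a,b,c$ in the form
$\prod_e x_e^e$. If a bounded number of variables account for almost all of
the size, we use a bound for trinomial equations from Section~\ref{s:tri}.
Otherwise one of the terms, say $c$, has divisors $m^r$ whose size we can
prescribe, and $a/b\equiv-1\bmod m^r$. Character sums then bound the number of
solutions by roughly $\rad(ab)^{1/2}$. This is smaller than $B^{1/r}$ unless
the exponents in $a$ and $b$ cluster near $r$, and in that case
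Theorem~\ref{t:cong} is strong. The constant $\theta_0$ comes from an extremal
problem which balances the two estimates. The lower bound needed for $r$ can
be computed from the proof, but it is very large. Unlike~\cite{bv}, we obtain
nothing for small $r$.

\section{Counting points on trinomial hypersurfaces}\label{s:tri}

Partition $\{1,\dots,n\}$ into three sets $I_1,I_2,I_3$, which may be empty.
Given $\e\in\NN^n$, put $M_j=\prod_{i\in I_j}x_i^{e_i}$. For nonzero integers
$a_1,a_2,a_3$, let $V\subset\mathbb A^n$ be the hypersurface
\[
a_1M_1+a_2M_2+a_3M_3=0.
\]
For $X\geq 2$, let $V(X)$ be the set of points of $V$ whose coordinates are
pairwise coprime positive integers not exceeding $X$.

\begin{theorem}\label{t:tri}
Let $n\geq1$ and $\ve>0$. If $\min_ie_i$ is sufficiently large in terms of $n$
and $\ve$, then $\#V(X)\ll_{\e,\ve}X^\ve$, uniformly in $a_1,a_2,a_3$.
\end{theorem}

When each $M_j$ involves a single variable, a quantitative version is given
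in~\cite[Theorem 1.2]{bv}. We follow that paper in combining the determinant
method with the $abc$ theorem for function fields and a divisibility argument.
The induction on dimension is of the kind used by Pila and Wilkie~\cite{pw}
and by Ellenberg, Lawrence and Venkatesh~\cite{elv}.

\subsection{Preliminary tools}

Varieties are taken over $\Qbar$. We use the standard fact that an irreducible
variety of degree $d$ is the common zero set of polynomials of degree at most
$d$. The first lemma is Broberg's extension~\cite{broberg} of a theorem of
Heath-Brown~\cite{hb-annals}. See~\cite[\S2]{elv} for the uniformity in $Y$.

\begin{lemma}\label{l:broberg}
Let $\ve>0$ and let $Y\subset\PP^n$ be irreducible, of dimension $k\geq1$ and
degree $d$. The rational points of $Y$ of height at most $X$ lie on
$O_{n,d,\ve}(X^{(k+1)/d^{1/k}+\ve})$ hypersurfaces of degree $O_{n,d,\ve}(1)$,
none of which contains $Y$. In particular, there are
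$O_{n,d,\ve}(X^{2/d+\ve})$ such points if $k=1$.
\end{lemma}

The references treat varieties defined over $\QQ$. For any other $Y$ it
suffices to take one hypersurface which contains a conjugate of $Y$ but not
$Y$ itself. The second lemma is Mason's inequality~\cite{mason}; see also
Brownawell and Masser~\cite{bm}.

\begin{lemma}\label{l:mason}
Let $u,v$ be nonconstant rational functions on a smooth projective curve of
genus $g$, with $1+u+v=0$. If all their zeros and poles lie in a finite set
$\Sigma$, then $\deg u\leq2g-2+\#\Sigma$.
\end{lemma}

\subsection{Subvarieties of small degree}

\begin{lemma}\label{l:small}
Let $Y\subset V$ be irreducible, of positive dimension and of degree at most
$d$. If $\min_ie_i>d^2+nd$, then $\#(Y\cap V(X))\ll_{n,d,\ve}X^\ve$ for any
$\ve>0$.
\end{lemma}

\begin{proof}
We may assume that no coordinate vanishes identically on $Y$. Fix $i$, say
with $i\in I_1$, and put $y=\prod_{j\neq i}x_j$. We claim that $y$ vanishes on
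$Y\cap\{x_i=0\}$.

Suppose that $P\in Y$ has $x_i(P)=0$ and $y(P)\neq0$. A general linear space
through $P$ of codimension $\dim Y-1$ meets $Y$ in a set of pure dimension
$1$, and meets $Y\cap\{x_i=0\}$ in a finite set. Hence $P$ lies on an
irreducible curve in $Y$, of degree at most $d$, on which no coordinate
vanishes identically. Its smooth projective model has genus at most
$(d-1)(d-2)/2$. On this model consider
\[
u=\frac{a_1M_1}{a_3M_3},\qquad v=\frac{a_2M_2}{a_3M_3}=-1-u.
\]
The function $u$ is nonzero, and vanishes to order at least $e_i$ at a point
above $P$. Thus $u$ and $v$ are nonconstant. Their zeros and poles lie above
the coordinate hyperplanes or the hyperplane at infinity, and so number at
most $(n+1)d$. Lemma~\ref{l:mason} gives $e_i\leq d(d-3)+(n+1)d$, contrary to
hypothesis. This proves the claim.

By the effective Nullstellensatz~\cite{kollar}, there are $K=O_{n,d}(1)$ and
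$F\in\Qbar[\x]$ of degree $O_{n,d}(1)$ such that $y^K=x_iF$ on $Y$. Regard the
equations $y^K=x_iF(\x)$, for $\x\in Y\cap V(X)$, as a linear system in the
coefficients of $F$. It is soluble, it has $O_{n,d}(1)$ unknowns, and its
entries are integers of size $X^{O_{n,d}(1)}$. By Cramer's rule it has a
rational solution with a common denominator $D_i\leq X^{O_{n,d}(1)}$.
Therefore $x_i\mid D_iy^K$, and so $x_i\mid D_i$, at every point of
$Y\cap V(X)$. Since this holds for each $i$, the divisor bound finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tri}]
Choose $d=d(n,\ve)$ with $n/d^{1/n}\leq\ve/(4n)$. Begin with the list of
irreducible components of $V$. Whenever a member $Y$ has positive dimension
and degree greater than $d$, apply Lemma~\ref{l:broberg} to its projective
closure, and replace $Y$ by the components of its intersections with the
resulting hypersurfaces. By B\'ezout's theorem these are
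$O_{\e,\ve}(X^{\ve/(2n)})$ varieties of smaller dimension and of degree
$O_{\e,\ve}(1)$. After fewer than $n$ rounds, $V(X)$ is covered by
$O_{\e,\ve}(X^{\ve/2})$ subvarieties of $V$, each of which is a point or has
degree at most $d$. Now apply Lemma~\ref{l:small} with $\ve/2$ in place of
$\ve$.
\end{proof}

\section{Counting solutions of monomial congruences}\label{s:cong}

Throughout this section $r$ is sufficiently large in terms of $\delta$, and
$(\e,\bal)$ is admissible. Implied constants may depend on
$\delta,r,\e,\bal,\mu$ and $\ve$, but not on $R,m,\lambda$. A variable with
$\alpha_i=0$ equals $1$ and can be deleted, so we assume that $k\geq1$ and
that every $\alpha_i$ is positive. Put $A=\sum_i\alpha_i$. Then $A\leq3$ and
$\#S(R,m,\lambda)\leq R^3$, so we may take $R$ to be large.

The map $\x\mapsto\x^{\e}$ is injective on $S(R,m,\lambda)$, since $x_i$ is
the product of the primes at which $\x^{\e}$ has valuation $e_i$. For a
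positive rational $\xi$ in lowest terms, $H(\xi)$ denotes the larger of its
numerator and denominator.

\subsection{The square-root bound}

We start with a moment argument of a standard kind.

\begin{lemma}\label{l:holder}
If $R^\delta\leq m\leq R^{3\delta}$, then
$\#S(R,m,\lambda)\ll R^{A/2+\delta}$.
\end{lemma}

\begin{proof}
Write $\mathbb E$ for the average over Dirichlet characters $\chi$ modulo
$m^r$. Put $T_i(\chi)=\sum_{x\leq R^{\alpha_i}}\chi(x)$ and
$s_i=\lceil A/\alpha_i\rceil$. For $r\geq6/\delta$ we have
$R^{s_i\alpha_i}\leq R^{2A}\leq m^r$. Thus two products of $s_i$ positive
integers up to $R^{\alpha_i}$ are congruent modulo $m^r$ only if they are
equal. Orthogonality and the divisor bound give
\[
\mathbb E\,|T_i(\chi)|^{2s_i}\ll R^{s_i\alpha_i+\ve}.
\]
If $m$ has $w$ distinct prime factors, the fibres of $\chi\mapsto\chi^{e_i}$
have at most $2|e_i|^{w}\ll R^\ve$ elements. Since $\sum_i1/(2s_i)\leq1$,
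H\"older's inequality yields
\[
\#S(R,m,\lambda)\leq\mathbb E\prod_{i=1}^k|T_i(\chi^{e_i})|
\leq\prod_{i=1}^k\left(\mathbb E\,|T_i(\chi^{e_i})|^{2s_i}\right)^{1/(2s_i)}
\ll R^{A/2+2\ve}.
\]
We take $\ve=\delta/2$.
\end{proof}

\subsection{Clustered exponents}

The next lemma is a simple relative of Bugeaud's estimates for linear forms in
two $m$-adic logarithms~\cite{bugeaud}. We prove it with Hermite--Pad\'e
approximants, in the manner of Mahler~\cite{mahler}.

\begin{lemma}\label{l:pade}
Let $L,D,s$ be positive integers with $D<s\leq r$ and $LD\leq r$. Let
$\xi,\eta$ be positive rationals whose numerators and denominators are coprime
to $m$. If
\[
\xi\equiv1\bmod m,\qquad \xi^s\equiv\eta\bmod m^r,\qquad \xi^s\neq\eta,
\]
then $m^{LD}\ll H(\xi)^DH(\eta)^L$.
\end{lemma}

\begin{proof}
If $\xi=1$ then $m^r\leq H(\eta)$, so suppose that $\xi\neq1$. For each
$0\leq j<L$, choose $A_{j,0},\dots,A_{j,L-1}\in\ZZ[z]$, not all zero, with
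$\deg A_{j,j}\leq D$ and $\deg A_{j,l}<D$ for $l\neq j$, such that
\[
F_j(z)=\sum_{l=0}^{L-1}A_{j,l}(z)z^{sl}
\]
is divisible by $(z-1)^{LD}$. This imposes $LD$ linear conditions on $LD+1$
coefficients, and the choice depends only on $L,D,s$. As $D<s$, these
coefficients belong to distinct powers of $z$ in $F_j$. By Vandermonde's
determinant, a nonzero polynomial with at most $LD$ terms cannot vanish to
order $LD$ at $1$. Hence $\deg A_{j,j}=D$, and it follows that
$\det(A_{j,l})$ has degree exactly $LD$.

Column operations replace the first column of $(A_{j,l})$ by $(F_j)$. The
determinant is therefore a nonzero constant multiple of $(z-1)^{LD}$, and does
not vanish at $\xi$. Thus $\sum_lA_{j,l}(\xi)\eta^l\neq0$ for some $j$. This
number is congruent to $F_j(\xi)$ modulo $m^r$, so its numerator is divisible
by $m^{LD}$. The numerator is $O(H(\xi)^DH(\eta)^L)$, as required.
\end{proof}

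We pass from many variables to two by Dirichlet's approximation theorem. This
device is familiar from the theory of linear forms in logarithms; see Bilu and
Bugeaud~\cite{bb}, who follow Bombieri and Cohen.

\begin{lemma}\label{l:cluster}
There exists $\kappa=\kappa(\delta)>0$ with the following property. If
$e_1,\dots,e_k$ lie in a union of at most $4/\delta$ intervals of length
$\kappa r$, and if $m\geq R^\delta$, then $\#S(R,m,\lambda)\ll m$.
\end{lemma}

\begin{proof}
Put
\[
n=\lfloor4/\delta\rfloor,\qquad L_0=\lceil24/\delta^2\rceil,\qquad
K=\lceil72L_0/\delta\rceil,\qquad \kappa=K^{-n-1}.
\]
Pick a point $c_jr$ in each interval. By Dirichlet's theorem there is an
integer $1\leq g\leq K^n$ such that each $gc_j$ is within $1/K$ of an integer.
Hence there are integers $h_i$ with $|ge_i/r-h_i|\leq2/K$. Let
$s=\lceil r/g\rceil$ and $f_i=sh_i-e_i$. As $r$ is large in terms of $\delta$,
we have
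\[
|h_i|\leq\frac{2g}{\delta},\qquad
|f_i|\leq|h_i|+\frac{2r}{gK}\leq\frac{3r}{gK}.
\]

Suppose that $\#S(R,m,\lambda)>m$. Then the set contains distinct $\x,\y$ with
$\x^{\mathbf h}\equiv\y^{\mathbf h}\bmod m$. Put
$\xi=\x^{\mathbf h}/\y^{\mathbf h}$ and $\eta=\x^{\mathbf f}/\y^{\mathbf f}$.
The number $\xi^s/\eta=\x^{\e}/\y^{\e}$ is congruent to $1$ modulo $m^r$, but
is not equal to $1$. We may therefore apply Lemma~\ref{l:pade} with $L=gL_0$
and $D=\lfloor r/L\rfloor\geq r/(2L)$. Since
\[
H(\xi)\leq R^{6g/\delta}\leq R^{\delta L/4},\qquad
H(\eta)\leq R^{9r/(gK)}\leq R^{18L_0D/K}\leq R^{\delta D/4},
\]
it gives $R^{\delta LD}\ll R^{\delta LD/2}$. This is impossible for large $R$.
\end{proof}

\subsection{The determinant method}

Let $\sigma_i\in\{\pm1\}$ be the sign of $e_i$. To $\x\in S(R,m,\lambda)$ we
attach the point
\[
(\xi,\tau)=(\x^{\boldsymbol\sigma},\x^{\e})\in\QQ^2,
\]
which determines $\x$.

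\begin{lemma}\label{l:det}
Suppose that $G>0$, that $\mu>\sqrt{9G/8}$ and that $m\geq R^\mu$. For each
integer $\xi_0$ coprime to $m$, there is a nonzero $F\in\ZZ[X,Y]$, of degree
$O(1)$ and with coefficients of size $R^{O(1)}$, such that $F(\xi,\tau)=0$ for
all $\x\in S(R,m,\lambda)$ with $\xi\equiv\xi_0\bmod m$.
\end{lemma}

\begin{proof}
Consider the centrally symmetric convex polygon
\[
P=\Bigl\{\sum_{j=1}^k t_j\alpha_j(-|e_j|,1):|t_j|\leq\tfrac12\Bigr\}.
\]
The area of a sum of segments is the sum of the areas of the parallelograms
spanned by pairs of them. Thus $P$ has area $rG$. Moreover,
\[
\max_{(u,v)\in P}|\sigma_iu+e_iv|
=\frac12\sum_{j=1}^k\alpha_j\bigl||e_i|-|e_j|\bigr|.
\]
Let $T$ be a large constant. Put $\Omega=TP\cap\ZZ^2$ and $W=\#\Omega$, and
let $L_i$ be the maximum of $|\sigma_iu+e_iv|$ on $\Omega$. Then
$W\sim rGT^2$ as $T\to\infty$, and $\sum_i\alpha_iL_i\leq TrG$.

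Form a matrix with a row for each $\x$ under consideration, a column for each
$(u,v)\in\Omega$, and integer entries
\[
\x^{\mathbf L}\xi^u\tau^v=\prod_{i=1}^kx_i^{L_i+\sigma_iu+e_iv}.
\]
Let $\mathcal D$ be any $W\times W$ minor. We bound each column using
$x_i\leq R^{\alpha_i}$. Since $\Omega=-\Omega$, the sum of $\sigma_iu+e_iv$
over $\Omega$ vanishes, and so
\begin{equation}\label{eq:upper}
|\mathcal D|\leq W!\,R^{WTrG}.
\end{equation}

Let $\nu$ be the least possible sum of the values of $i+rj$ at $W$ distinct
points $(i,j)\in\ZZ_{\geq0}^2$. The triangle $i+rj\leq Z$ contains
$\sim Z^2/(2r)$ such points, and the mean value of $i+rj$ on them is
$\sim2Z/3$. Therefore
\begin{equation}\label{eq:nu}
\nu\sim\tfrac23W\sqrt{2rW}\sim WTr\sqrt{8G/9}\qquad(T\to\infty).
\end{equation}
In the ring $\ZZ/m^\nu\ZZ$ we can write $\xi=\xi_0(1+my)$ and
$\tau=\lambda(1+m^rz)$, where $y,z$ depend only on the row. In this ring the
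binomial series terminate, and
\[
\x^{\mathbf L}\xi^u\tau^v=\sum_{0\leq i,j\leq\nu}
\left(\x^{\mathbf L}y^iz^j\right)\cdot m^{i+rj}\cdot
\xi_0^u\lambda^v\binom ui\binom vj.
\]
This expresses our matrix as a product of three matrices, the middle one being
diagonal with entries $m^{i+rj}$. The Cauchy--Binet formula now shows that
$m^\nu\mid\mathcal D$.

We have $\mu\sqrt{8G/9}>G$, so by \eqref{eq:nu} we can fix $T$ such that
$\mu\nu>WTrG$. For large $R$, \eqref{eq:upper} then forces $\mathcal D=0$.
Hence the matrix has rank less than $W$. By Cramer's rule its columns satisfy
a nontrivial relation with integer coefficients of size $R^{O(1)}$.
Multiplying the corresponding Laurent polynomial by a monomial gives $F$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{t:cong}}

Let $m_0\in[R^\delta,R^{3\delta}]$ be a divisor of $m$. If $G=0$ then
$k\leq2$, and the theorem follows from Lemma~\ref{l:cluster}. Otherwise we
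apply Lemma~\ref{l:det} to each of the at most $m$ classes $\xi_0$, and factor
the resulting polynomials over $\ZZ$. By Gelfond's
inequality~\cite[Lemma 1.6.11]{bg}, the factors also have coefficients of size
$R^{O(1)}$. Thus the following result completes the proof.

\begin{lemma}\label{l:curve}
Let $F\in\ZZ[X,Y]$ be nonconstant and irreducible, of degree $O(1)$ and with
coefficients of size $R^{O(1)}$. Then $F(\xi,\tau)=0$ for only
$O(R^{13\delta})$ elements $\x\in S(R,m,\lambda)$.
\end{lemma}

\begin{proof}
If $F$ is not absolutely irreducible, its rational zeros lie on two distinct
conjugate components, and so number $O(1)$. Suppose that $F$ is absolutely
irreducible, and let $d=\deg_YF$.

Assume first that $d>1/\delta$. Embed the curve $F=0$ in $\PP^3$ by
$(1:X:X^r:Y)$. The closure of the image has degree $O(1)$. This degree is at
least $rd$, since $X^r$ is a ratio of coordinates and has degree $rd$ as a
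function on the curve. Our points have height at most
$H(\xi)^rH(\tau)\leq R^{6r}$. By Lemma~\ref{l:broberg} there are
$O(R^{12/d+\delta})=O(R^{13\delta})$ of them.

Now assume that $d\leq1/\delta$, and let $(u,v)$ run over the exponents of the
monomials $X^uY^v$ occurring in $F$. Let $I$ be the set of $i$ for which the
minimum of $\sigma_i(u+|e_i|v)$ is attained at least twice. The functions
\[
t\mapsto\min_{(u,v)}(u+tv),\qquad t\mapsto\max_{(u,v)}(u+tv)
\]
are piecewise linear, with monotone slopes in $\{0,\dots,d\}$, so each has at
most $d$ corners. If $i\in I$, then $|e_i|$ is a corner of the first function
when $\sigma_i=1$, and of the second when $\sigma_i=-1$. Hence
$\#I\leq2d\leq2/\delta$.

Let $\Pi$ be the product of the nonzero coefficients of $F$, and suppose that
$F(\xi,\tau)=0$. If a prime $\ell\nmid\Pi$ divides $x_i$, the terms of
$F(\xi,\tau)$ have $\ell$-adic valuations $\sigma_i(u+|e_i|v)$. The least of
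these must occur twice, and so $i\in I$. As $x_i$ is squarefree, it follows
that $x_i\mid\Pi$ for all $i\notin I$. There are therefore $O(R^\delta)$
choices for these variables. Once they are fixed, those indexed by $I$ satisfy
a congruence $\prod_{i\in I}x_i^{e_i}\equiv\lambda'\bmod m_0^r$. By
Lemma~\ref{l:cluster} this has $O(m_0)=O(R^{3\delta})$ relevant solutions.
\end{proof}

\section{Sums of three powerful numbers}

We now prove Theorems~\ref{t:main}--\ref{t:typical}. Fix a small $\delta>0$,
and let $r$ be sufficiently large in terms of $\delta$. The constants implied
by $O(\delta)$ are absolute. Put
\[
R=B^{1/r},\qquad E=\lfloor r/\delta\rfloor,\qquad M=\lceil E^2/\delta\rceil,
\]
and assume that $R\geq 2$. We consider all triples $(n_1,n_2,n_3)$ of pairwise
coprime $r$-full numbers with $n_1+n_2=n_3\leq B$. These include the triples
$(a,b,c)$ counted by $N(B)$. As in~\cite{bblt,bv}, we sort the prime factors
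by multiplicity. Write
\[
n_j=w_j\prod_{e=r}^Ex_{j,e}^e,
\]
where $x_{j,e}$ is the product of the primes dividing $n_j$ exactly $e$ times.
The product of all the $x_{j,e}$ is squarefree. Each $w_j$ is $(E+1)$-full,
and so takes $O_{r,\delta}(R^\delta)$ values.

Let $\alpha_{j,e}$ be the least element of $M^{-1}\ZZ$ with
$x_{j,e}\leq R^{\alpha_{j,e}}$, and call $(\alpha_{j,e})$ the \emph{type} of
the triple. For each $j$, and each set $J$ of exponents, we have
\begin{equation}\label{eq:type}
\sum_{e=r}^Ee\alpha_{j,e}\leq r+\delta,\qquad
R^{-\delta}\prod_{e\in J}R^{\alpha_{j,e}}\leq\prod_{e\in J}x_{j,e}
\leq\prod_{e\in J}R^{\alpha_{j,e}}.
\end{equation}
The types belong to a finite set depending only on $r$ and $\delta$. Fix one
that occurs, let $N^*(B)$ be the number of triples of this type, and put
\[
\Delta=\limsup_{B\to\infty}\frac{\log(1+N^*(B))}{\log R}.
\]
It suffices to bound $\Delta$ for each type.

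Call an index $(j,e)$ \emph{small} if $\alpha_{j,e}\leq\delta$, and
\emph{large} otherwise. For each $j$ there are at most $2/\delta$ large
indices. Let
\[
\rho_j=\sum_{e}\alpha_{j,e},\qquad
\omega_j=\sum_{e:\,\alpha_{j,e}\leq\delta}\alpha_{j,e}.
\]
Given a permutation $(h,j,l)$ of $(1,2,3)$, let
$\mathcal I=\{h,j\}\times\{r,\dots,E\}$. We give $(h,e)$ the signed exponent
$e$, and $(j,e)$ the signed exponent $-e$. By \eqref{eq:type}, every
$I\subset\mathcal I$ then defines an admissible pair. Write $G(I)$ for the
associated quantity \eqref{eq:G}, and put
$\phi(I)=\sum_{i\in\mathcal I\setminus I}\alpha_i$.

\begin{lemma}\label{l:bounds}
We always have
\begin{equation}\label{eq:three}
\Delta\leq\omega_1+\omega_2+\omega_3+O(\delta).
\end{equation}
If $\omega_l\geq2\delta$, then the following also hold.
\begin{enumerate}
\item[(i)] $\Delta\leq\frac12(\rho_h+\rho_j)+O(\delta)$.
\item[(ii)] If the signed exponents of $I\subset\mathcal I$ lie in at most
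$4/\delta$ intervals of length $\kappa r$, then
$\Delta\leq\phi(I)+O(\delta)$. In particular,
$\Delta\leq\omega_h+\omega_j+O(\delta)$.
\item[(iii)] If $\omega_l\geq\max\{\omega_h,\omega_j\}$, then
$\Delta\leq\phi(I)+\sqrt{9G(I)/2}+O(\delta)$ for every $I\subset\mathcal I$.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove \eqref{eq:three}, fix $w_1,w_2,w_3$ and the variables with small
index. At most $6/\delta$ variables remain, each bounded by $R$.
Theorem~\ref{t:tri} leaves $O_{r,\delta}(R^\delta)$ choices for them.

Suppose that $\omega_l\geq2\delta$. Adding small indices one at a time, we
find a set $J_0$ with $2\delta\leq\sum_{e\in J_0}\alpha_{l,e}\leq3\delta$. Let
$J\supset J_0$ and $m=\prod_{e\in J}x_{l,e}$. By \eqref{eq:type}, the divisor
of $m$ corresponding to $J_0$ lies in $[R^\delta,R^{3\delta}]$. Since
$m^r\mid n_l$, we have $n_h/n_j\equiv\pm1\bmod m^r$, with the sign determined
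by $l$. Fix $m$. Then fix $w_h,w_j$ and the variables indexed by
$\mathcal I\setminus I$, in $O_{r,\delta}(R^{\phi(I)+2\delta})$ ways. The
vector $(x_i)_{i\in I}$ now determines the triple, and lies in a set
$S(R,m,\lambda)$ with $\lambda$ fixed.

For $J=J_0$ there are at most $R^{3\delta}$ choices of $m$. Part (i) follows
from Lemma~\ref{l:holder} with $I=\mathcal I$, and part (ii) from
Lemma~\ref{l:cluster}. For the last assertion of (ii), take $I$ to be the set
of large indices in $\mathcal I$.

For (iii), put $\mu=\sqrt{9G(I)/8}+\delta$. If $\omega_l<\mu+3\delta$, then
(ii) gives $\Delta\leq2\omega_l+O(\delta)\leq2\mu+O(\delta)$, which suffices.
Otherwise we enlarge $J_0$ by small indices to a set $J$ with
$\mu+3\delta\leq\sum_{e\in J}\alpha_{l,e}\leq\mu+4\delta$. Then
$R^\mu\leq m\leq R^{\mu+4\delta}$. Summing the bound of Theorem~\ref{t:cong}
over $m$ gives $\Delta\leq\phi(I)+2\mu+O(\delta)$.
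\end{proof}

We shall apply (iii) with $I$ obtained by discarding the largest exponents.
The next lemma optimizes over how many are discarded.

\begin{lemma}\label{l:opt}
Let $t_1\geq\dots\geq t_k\geq1$, let $\alpha_1,\dots,\alpha_k\geq0$, and let
$D>0$. Suppose that $A=\sum_i\alpha_i\geq2D$ and that
\begin{equation}\label{eq:hyp}
D\leq\sum_{i\leq n}\alpha_i+
\Bigl(\frac92\sum_{n<i<j\leq k}\alpha_i\alpha_j(t_i-t_j)\Bigr)^{1/2}
\qquad(0\leq n\leq k).
\end{equation}
Then $D\leq\frac12\theta_0\sum_it_i\alpha_i$.
\end{lemma}

\begin{proof}
Let $t(s)$ be the step function on $[0,A]$ taking the values $t_1,\dots,t_k$
on consecutive intervals of lengths $\alpha_1,\dots,\alpha_k$. Define
\[
\Gamma(s)=\iint_{s<u<v<A}(t(u)-t(v))\,du\,dv.
\]
The derivative $\Gamma'(s)=-\int_s^A(t(s)-t(v))\,dv$ is constant on each step,
so $s+\sqrt{9\Gamma(s)/2}$ is concave there. By \eqref{eq:hyp} this function
is at least $D$ at the ends of each step, and hence everywhere. Therefore
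\begin{equation}\label{eq:Gamma}
\Gamma(s)\geq\tfrac29(D-s)^2\qquad(0\leq s\leq D).
\end{equation}

Put $K(s)=\int_s^A(t(u)-1)\,du$ and $J(s)=\int_s^AK(u)\,du$. Then
\[
\Gamma(s)=\int_s^A(t(u)-1)(A+s-2u)\,du=(A-s)K(s)-2J(s).
\]
It follows that $J(s)/(A-s)^2$ has derivative $-\Gamma(s)/(A-s)^3$. As
$J(D)\geq0$, we obtain
\[
K(0)=\frac{\Gamma(0)+2J(0)}{A}
\geq\frac{\Gamma(0)}A+\int_0^D\frac{2A\,\Gamma(s)}{(A-s)^3}\,ds
=\Gamma(0)f'(0)+\int_0^D\Gamma(s)f''(s)\,ds,
\]
where $f(s)=s/(A-s)$. Inserting \eqref{eq:Gamma} and integrating by parts
twice gives $K(0)\geq\frac49\int_0^Df(s)\,ds$. Thus
\[
\sum_it_i\alpha_i=A+K(0)\geq A+\frac49\int_0^D\frac{s\,ds}{A-s}.
\]
For $A\geq2D$ the derivative of the right side with respect to $A$ is at least
$1-\frac29>0$. Hence the right side is at least its value at $A=2D$, which is
\[
2D+\tfrac49(2\log2-1)D=2D/\theta_0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
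Fix a type, and choose $(h,j,l)$ with $\omega_l$ maximal. If
$\omega_l<2\delta$, then $\Delta=O(\delta)$ by \eqref{eq:three}. Otherwise
Lemma~\ref{l:bounds} provides an absolute constant $C_0$ such that
$D=\Delta-C_0\delta$ satisfies
\[
2D\leq\sum_{i\in\mathcal I}\alpha_i,\qquad
D\leq\phi(I)+\sqrt{9G(I)/2}\quad(I\subset\mathcal I).
\]
Let $e_i$ be the signed exponent of $i\in\mathcal I$, and order $\mathcal I$
so that $t_i=|e_i|/r$ is nonincreasing. We have
$\sum_it_i\alpha_i\leq2+\delta$ by \eqref{eq:type}. If $D>0$, then
Lemma~\ref{l:opt} gives $D\leq\theta_0(1+\delta/2)$. In all cases
$\Delta\leq\theta_0+O(\delta)$, which is less than $\theta$ if $\delta$ is
small enough in terms of $\theta$. Summing over the finitely many types gives
$N(B)\ll_{\theta,r}R^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:typical}]
Take $\delta$ small in terms of $\ve$, and put $\gamma=\kappa\delta^2$.
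Consider the type of a triple $(a,b,c)$ as in the theorem. We claim that
\begin{equation}\label{eq:window}
\sum_{e\notin[p,p+\kappa r]}\alpha_{1,e}\leq2\delta,\qquad
\sum_{e\notin[q,q+\kappa r]}\alpha_{2,e}\leq2\delta.
\end{equation}
We have $\alpha_{1,e}=0$ for $e<p$, so for the first inequality we may assume
that $p\leq E$. Since $\rad(b)\leq B^{1/q}$, we have
$\rad(a)\geq B^{1/p}R^{-\gamma}$, whence
\[
\prod_{e>p+\kappa r}x_{1,e}^{\kappa r}\leq\frac{a}{\rad(a)^p}
\leq R^{p\gamma}\leq R^{\kappa r\delta}.
\]
Now \eqref{eq:type} gives the first inequality, and the second is proved in
the same way.

If every $\omega_l$ is less than $2\delta$, then $\Delta=O(\delta)$ by
\eqref{eq:three}. Otherwise let $l$ be the largest index with
$\omega_l\geq2\delta$. Let $I$ consist of the members of $\mathcal I$ which
have the form $(1,e)$ with $e\in[p,p+\kappa r]$, or $(2,e)$ with
$e\in[q,q+\kappa r]$, or which are large indices $(3,e)$. If $l\neq3$ then
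$\omega_3<2\delta$, so \eqref{eq:window} gives $\phi(I)\leq4\delta$ in every
case. Lemma~\ref{l:bounds}(ii) again yields $\Delta=O(\delta)$. Thus
$\Delta<\ve$ for all the types in question.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:wide}]
We first note that every type satisfies
\begin{equation}\label{eq:half}
\Delta\leq\tfrac12(\rho_1+\rho_2)+O(\delta).
\end{equation}
For $\omega_3\geq2\delta$ this is Lemma~\ref{l:bounds}(i). For
$\omega_3<2\delta$ we have the stronger bound
$\Delta\leq\min\{\omega_1,\omega_2\}+O(\delta)$. Indeed, this follows from
Lemma~\ref{l:bounds}(ii) if $\max\{\omega_1,\omega_2\}\geq2\delta$, and from
\eqref{eq:three} if not.

Put $\beta=r/p+r/q$, so that $1/C\leq\beta\leq2$. Let $\gamma\leq1$ be given
by Theorem~\ref{t:typical} with $\ve=1/(4C)$. The triples with
$\rad(ab)\geq R^{\beta-\gamma}$ contribute $O_{C,r}(R^{\beta/4})$. To count
the others, choose $\delta$ afresh, small in terms of $\gamma$. By
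\eqref{eq:type} their types have $\rho_1+\rho_2\leq\beta-\gamma+2\delta$, and
so \eqref{eq:half} gives $\Delta<\beta/2-\gamma/4\leq\beta(1/2-\gamma/8)$. The
theorem follows with $\vartheta=1/2-\gamma/8$.
\end{proof}

\begin{remark}
The constant in Lemma~\ref{l:opt} corresponds to $A=2D$ and the limiting
profile $t(s)=1+\frac49\max\{0,\log(2-s/D)\}$. We do not expect $\theta_0$ to
be the exact limit of the method, since we have used only that $m^r$ divides
$n_l$, whereas higher powers may do so. A bound $B^{o(1/r)}$ appears to need a
further idea. If the exponents are spread evenly over $[r,2r]$, then none of
the bounds in Lemma~\ref{l:bounds} tends to $0$ as $r\to\infty$.
\end{remark}

\end{document}
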